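\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{as}[theor]{Assumptions}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\sA}{\mathsf A}
\newcommand{\tr}{\mathsf t}
\newcommand{\Ly}{\operatorname{Ly}}
\newcommand{\kdv}{U^{\rm kdv}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Long water waves over a random bottom]{Justification of the KdV--Burgers limit for water waves over a random bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

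\begin{document}

\begin{abstract}
We study two-dimensional gravity waves of wavelength $\e^{-1}$ and amplitude $\e^2$ over a random bottom of amplitude $O(\sqrt\e)$ that varies on the scale of the depth. Long-wave models for random bottoms go back to Rosales and Papanicolaou and were so far formal. We prove that, with high probability, the full water wave equations have a solution on the KdV time scale. It is uniformly close to two randomly shifted pulses that solve the KdV--Burgers equation, with an explicit viscosity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

\subsection{General setting}

Over a flat bottom, gravity waves of wavelength $\e^{-1}$ and amplitude $\e^2$ obey the Korteweg--de Vries equation up to times of order $\e^{-3}$, see \cite{Cr,SW,AL}. In 1983, Rosales and Papanicolaou \cite{RP} studied formally what becomes of this description when the bottom is random and varies much faster than the wave. For bottoms of amplitude $\e$, de Bouard, Craig, D\'iaz-Espinosa, Guyenne and Sulem \cite{dB} derived an equation of KdV type with a Brownian phase, see also \cite{CGS}. They checked its consistency, and noted that no rigorous result was available for such rapidly varying bottoms. For stronger disorder, backscattering should damp the wave. Dissipative KdV equations were obtained formally by Mei and Li \cite{ML}, for bottoms varying on the scale of the wave, and by Garnier, Mu\~noz Grajales and Nachbin \cite{GMN}, who start from a Boussinesq system.

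The rigorous results we know concern other situations. Linear pulses in random layers are described by the O'Doherty--Anstey theory \cite{CF,FGPS}. Nonlinear water waves are treated in \cite{AL,Ch} when the bottom varies on the scale of the wave. KdV limits are known for a periodic Boussinesq model \cite{BDS} and for random lattices under a transparency condition \cite{MW}. For independent lattice coefficients, the attenuation is derived formally in \cite{HMWW}.

In this article we prove convergence for the full water wave equations, without surface tension, for all bottom amplitudes up to the size $\sqrt\e$ at which damping appears.

Related to ours is the work of Gloria and Lee \cite{GL} on a different regime, that of shallow water waves of order one. They observe that a Dirichlet condition on one side of the strip gives bounded correctors for any bounded bottom, and that at small contrast these correctors are Fourier multipliers of the bottom. They then replace each singular multiplier by a regular one that agrees with it on the relevant frequencies. We use the first two observations in Lemmas~\ref{lem:p} and~\ref{lem:stat}. The last device resembles \eqref{e:J}, which generates correctors of all orders. In \cite{GL} resonant frequencies are excluded by assumption. Here they cannot be, and they are what produces the viscosity.

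\subsection{Formulation of the water wave problem}

Depth and gravity are normalized to one, and the fluid occupies $\{-1+\sigma b(x)<z<\zeta(t,x)\}$. We use the Zakharov/Craig--Sulem unknowns, with the trace of the velocity potential replaced by its $x$-derivative $v$. The stream function $\Theta$ is harmonic in the fluid, vanishes on the bottom, and satisfies $(\partial_z-\zeta_x\partial_x)\Theta=v$ on the surface. The mass flux is
\[
q=\K(\zeta)v:=\Theta|_{z=\zeta},
\]
so that the usual Dirichlet-to-Neumann operator is $-\partial_x\K(\zeta)\partial_x$. The vertical and horizontal velocities at the surface, and the Bernoulli term, are
\[
B=\frac{\zeta_xv-q_x}{1+\zeta_x^2},\qquad V=v-B\zeta_x,\qquad \mathcal B=\tfrac12v^2-\tfrac12(1+\zeta_x^2)B^2 .
\]
The waves are generated from rest by a slowly varying source, which is switched off at time $0$:
\begin{equation}\label{e:ww}
\begin{cases}
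\partial_t\zeta+\partial_xq=\e^3(f_++f_-)(\e t,\e x),\\
\partial_tv+\partial_x(\zeta+\mathcal B)=\e^3(f_+-f_-)(\e t,\e x),\\
(\zeta,v)=0\quad\text{for }t\le-1/\e .
\end{cases}
\end{equation}
For $t\ge0$ this is the free water wave system. If $f_-=-f_+$, the source is a surface pressure.

\subsection{Main result}

\begin{as}\label{as}
\leavevmode
\begin{itemize}
\item The process $b$ is stationary and centered, and has a finite range of dependence. Almost surely $|b|\le1$, and $|b'|$ is bounded by a deterministic constant.
\item The amplitude $\sigma=\sigma_\e\geq0$ satisfies $\sigma^2/\e\to\kappa\in[0,\infty)$.
\item The functions $f_\pm(t_1,X)$ are in the Schwartz class and vanish for $t_1\notin[-1,0]$.
\end{itemize}
\end{as}

Let $\Upsilon$ be the bounded harmonic function in the fluid at rest that equals $0$ on the bottom and $1$ on $\{z=0\}$. Set
\[
p=\partial_z\Upsilon(\cdot,0),\qquad c=(\E p)^{-1/2},\qquad \theta(x)=\frac xc+\frac\sigma2\int_0^xb,
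\]
\[
\Gamma=\int_\R\E[b(0)b(x)]\,dx,\qquad \nu=\frac{\kappa\Gamma}8 .
\]
Let $u_\pm(\tau,X)$ solve
\begin{equation}\label{e:kdvb}
\partial_\tau u_\pm\pm\tfrac32u_\pm\partial_Xu_\pm\pm\tfrac16\partial_X^3u_\pm=\nu\,\partial_X^2u_\pm,
\qquad u_\pm(0,X)=\int f_\pm(t_1,X\pm t_1)\,dt_1 .
\end{equation}
For every $\nu\ge0$, this problem has a unique global solution that is smooth in time with values in $H^\infty(\R)$, see \cite{BS,MR}. With $e_\pm=(1,\pm1)$, define
\[
\kdv(t,x)=\e^2\sum_\pm u_\pm\big(\e^3t,\e(\theta(x)\mp t)\big)\,e_\pm .
\]

\begin{theor}\label{th}
Let Assumptions~\ref{as} hold. Fix any $T>0$ and any sufficiently large $s$. With probability tending to one as $\e\downarrow0$, system \eqref{e:ww} has a unique solution in $C^2((-\infty,T\e^{-3}];H^s(\R)^2)$, and
\[
\e^{-2}\sup_{0\le t\le T\e^{-3}}\ \sup_{x\in\R}\big|(\zeta,v)(t,x)-\kdv(t,x)\big|\longrightarrow0\qquad\text{in probability}.
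\]
\end{theor}

\subsection{Discussion of the result and examples}

Every pair of Schwartz profiles, including solitons, occurs as $u_\pm(0,\cdot)$: take $f_\pm=\rho(t_1)u_\pm(0,X\mp t_1)$ with $\int\rho=1$. The result is not an ensemble average. The profiles are deterministic, and the realization enters only through $\theta$. By Donsker's theorem, $z\mapsto\e\theta(z\e^{-3})-z\e^{-2}/c$ converges in law to $\sqrt{2\nu}$ times a Brownian motion.

If $\sigma=o(\sqrt\e)$, the limit is KdV. This includes the regime $\sigma=\e$ of \cite{dB}. The additional linear term found there for non-reversible statistics does not appear in our limit. If $\kappa\Gamma>0$, the $L^2$ norm of a nonzero profile decreases strictly, and the KdV approximation fails. The total energy is conserved, so the difference is carried by a scattered wave of small amplitude.

For an example, take $b=\sum_i\xi_i\varphi(\cdot-x_i)$, where $\varphi$ is a small smooth bump, the $\xi_i$ are independent fair signs, and $\{x_i\}$ is a Mat\'ern hard-core process of intensity $\lambda$. Then $\Gamma=\lambda(\int\varphi)^2$. Bumps of zero area thus give KdV even for $\sigma=\sqrt\e$.

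We do not obtain a rate of convergence. The state at $t=0$ is well prepared, because it is generated by a slow source, and we claim nothing for ill-prepared Cauchy data.

\subsection{Outline of article}

Section~\ref{s:formal} is heuristic and is not used in the proofs. Section~\ref{s:DN} describes $\K(\zeta)$ and the corrector $p$. Section~\ref{s:lin} treats linear waves and contains the probabilistic core of the argument. Approximate solutions of any order are built in Section~\ref{s:app}, and Theorem~\ref{th} is proved in Section~\ref{s:proof}.

\subsection*{Notation}
We write $T_\e=T\e^{-3}$ and $D=-i\partial_x$. The parameter $\e$ is small, and $\sigma\lesssim\sqrt\e$. Constants depend neither on $\e$ nor on the realization of $b$. We often use
\begin{equation}\label{e:GN}
\|U\|_{L^\infty}^2\lesssim\|U\|_{L^2}\|\partial_xU\|_{L^2}.
\end{equation}

\section{Formal asymptotic analysis}\label{s:formal}

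For linear long waves $v\approx pq$, so that $\zeta_t+q_x=0$ and $pq_t+\zeta_x=0$. On large scales $p\approx1+\sigma b$. At time frequency $\e\omega$, the amplitudes of the right- and left-going waves satisfy
\[
a_+'=\bar{\mathsf n}\,a_-,\qquad a_-'=\mathsf n\,a_+,\qquad \mathsf n\approx\tfrac i2\e\omega\sigma b\,e^{2i\e\omega\theta}.
\]
Eliminating $a_-$ and averaging gives $a_+'\approx-\frac18\e^2\sigma^2\Gamma\omega^2a_+$, which is the viscosity in \eqref{e:kdvb}. The scattered wave has energy comparable to that of the pulse, but it is spread over a length $\e^{-3}$. It should therefore be small in $L^\infty$ and evolve linearly, like the remainder in a profile decomposition \cite{BG}.

Stability is a separate difficulty. Since $V\approx pq$, the gradient $V_x$ has size $\sigma\e^2$, which may be much larger than $\e^3$. The classical energy estimates then do not reach the time $\e^{-3}$. The Hessian of the Hamiltonian is almost conserved, but it is indefinite at high frequencies. We shall combine it with the wave action \cite{BrG}, which is the adiabatic invariant of short waves.

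\section{The Neumann-to-Dirichlet map and its corrector}\label{s:DN}

\subsection{Structure of the map}

Set $\mathsf k(\xi)=\tanh(\xi)/\xi$ and $\mathsf d(\xi)=(\xi\coth\xi-1)/\xi^2$, and denote by the same letters the associated multipliers. Their kernels are integrable against $e^{|x|}$. Moreover $\mathsf k^{-1}=1-\partial_x\mathsf d\,\partial_x$ and $\mathsf d(0)=\frac13$. For an operator with kernel $R$, put
\[
|R|_n=\sum_{i+j\le n}\Big(\sup_x\int dy+\sup_y\int dx\Big)e^{|x-y|/2}|\partial_x^i\partial_y^jR(x,y)| .
\]
The norm $|\cdot|_0$ is submultiplicative and dominates the operator norms on $L^2$ and $L^\infty$.

\begin{lem}\label{lem:K}
Let $\sigma+\|\zeta\|_{W^{6,\infty}}$ be small. Then $\K(\zeta)$ is symmetric, positive and invertible. If $R(\zeta)$ denotes $\K(\zeta)-\mathsf k$ or $\K(\zeta)^{-1}-\mathsf k^{-1}$, then
\[
|R(0)|_n\le C_n\sigma,\qquad |R(\zeta)|_n\le C_n(1+\|\zeta\|_{W^{n+6,\infty}}).
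\]
The map $R$ is smooth from $W^{n+6,\infty}$ to the norm $|\cdot|_n$, with derivatives bounded on bounded sets. Finally,
\begin{equation}\label{e:shape}
d\K(\zeta)[h]v=Vh-\K(\zeta)\partial_x(Bh).
\end{equation}
\end{lem}

\begin{proof}
Symmetry and positivity follow from Green's formula. Let $\mathsf G$ be the Dirichlet Green function of $\{-1+\sigma b<z<1\}$, and $\mathsf G_\flat$ that for $\sigma=0$. Both lie between the explicit Green functions of the strips $\{-1\pm\sigma<z<1\}$. By interior estimates, $\mathsf G-\mathsf G_\flat$ and all its derivatives are $O(\sigma e^{-|x-x'|})$ for $|z|,|z'|\le\frac14$.

Look for $\Theta=\int\mathsf G(\cdot,(y,\zeta(y)))g(y)\,dy$. The jump relations give $q=\mathsf Sg$ and $v=(\frac12+\mathsf T)g$. For $\sigma=0$ and $\zeta=0$ we have $\mathsf S=\frac12\mathsf k$ and $\mathsf T=0$. Near the diagonal, the logarithmic singularity contributes to the kernels of $\mathsf S-\frac12\mathsf k$ and $\mathsf T$ the terms
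\[
-\frac1{4\pi}\log\Big(1+\Big(\frac{\zeta(x)-\zeta(y)}{x-y}\Big)^2\Big),\qquad
-\frac1{2\pi}\frac{\zeta(x)-\zeta(y)-\zeta'(x)(x-y)}{(x-y)^2+(\zeta(x)-\zeta(y))^2}.
\]
These are smooth functions of averages of $\zeta'$ and $\zeta''$ over $[x,y]$. The other contributions are smooth functions of $(x,y,\zeta(x),\zeta(y),\zeta'(x))$ that decay like $e^{-|x-y|}$. By Moser's inequalities, $\mathsf S-\frac12\mathsf k$ and $\mathsf T$ have the properties claimed for $R$, with $n+2$ in place of $n+6$. Now $\K=2\mathsf S(1+2\mathsf T)^{-1}$, and
\[
(1+2\mathsf T)^{-1}=1-2\mathsf T+4\mathsf T(1+2\mathsf T)^{-1}\mathsf T .
\]
The middle inverse is a Neumann series in $|\cdot|_0$, and derivatives fall only on the outer factors. This proves the claims for $\K-\mathsf k$. The same argument applies to $\K^{-1}=(1+\mathsf k^{-1}(\K-\mathsf k))^{-1}\mathsf k^{-1}$.

Formula \eqref{e:shape} is the shape derivative of \cite{La}. Indeed, the variation of $\Theta$ is harmonic, vanishes on the bottom, and has Neumann datum $-\partial_x(Bh)$, while $\partial_z\Theta=V$ on the surface.
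\end{proof}

\subsection{The corrector}

Write $\K_0=\K(0)$. The first lemma uses no statistical assumption.

\begin{lem}\label{lem:p}
We have $\K_0^{-1}=p-\partial_x\mathcal T\partial_x$. For all $n$, $\|p-1\|_{W^{n,\infty}}\lesssim\sigma$, and $\mathcal T-\mathsf d$ has norm $O(\sigma)$ on $H^n$ and on $W^{n,\infty}$.
\end{lem}

\begin{proof}
Let $R=\K_0^{-1}-\mathsf k^{-1}$. Approximating $1$ by cut-offs and using the maximum principle gives $p=\K_0^{-1}1=1+R1$. Since $R$ is symmetric,
\[
\int fRf-\int(R1)f^2=-\iint_{x<y}R(x,y)\Big(\int_x^yf'\Big)^2dx\,dy .
\]
Hence the formula holds if $\mathcal T-\mathsf d$ has the kernel $-\iint_{x<s\wedge s',\,y>s\vee s'}R$. This kernel is $O(\sigma e^{-|s-s'|/2})$. Commuting with $\partial_x$ replaces $R$ by $(\partial_x+\partial_y)R$, which gives the higher-order bounds.
\end{proof}

From now on $L=20T_\e$ and $\varrho=\log^2(1/\e)$.

\begin{lem}\label{lem:stat}
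There is a stationary centered process $\mu$, with range of dependence $\varrho$, such that $|\mu|\lesssim\sigma$ and $|c^2p-1-\mu|\le\e^{10}$. Its covariance $\mathcal C$ satisfies $|\mathcal C(x)|\lesssim\sigma^2e^{-|x|/C}$ and $\e^{-1}\int\mathcal C\to\kappa\Gamma$. Moreover,
\begin{equation}\label{e:phase}
\e\sup_{|x|\le L}\Big|\int_0^x\big(\tfrac\mu c-\sigma b\big)\Big|\to0\quad\text{in probability}.
\end{equation}
\end{lem}

\begin{proof}
By the maximum principle, $|\Upsilon-1-z|\le\sigma$. Suppose that two bottoms agree on $(x-l,x+l)$. The difference of their functions $\Upsilon$ is then bounded there by the barrier $C\sigma\cosh(\cdot-x)\cos(z+\frac12)/\cosh l$. Their values of $p(x)$ thus differ by $O(\sigma e^{-l})$.

Let $p_l(x)$ be the value of $p(x)$ computed after cutting $b$ off smoothly at distance between $l/4$ and $l/3$ from $x$. For large $l$, this is a stationary process of range $l$, and $|p-p_l|\lesssim\sigma e^{-l/4}$. The covariance of $p$ is therefore $O(\sigma^2e^{-|x|/4})$, and we take $\mu=c^2(p_\varrho-\E p_\varrho)$.

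Next, let $h$ be bounded and harmonic in $\{-1-\sigma<z<0\}$, with value $b$ below and $0$ above. It is $\frac12$-H\"older continuous. Hence $\Upsilon-(1+z-\sigma h)$ is $O(\sigma^{3/2})$ on the boundary of the fluid, and so everywhere. This gives
\[
\mu=\sigma\frac{D}{\sinh D}\,b+O(\sigma^{3/2})\quad\text{in }L^\infty .
\]
The symbol equals $1$ at the origin, so the limit of $\e^{-1}\int\mathcal C$ follows by dominated convergence. The multiplier $(\xi/\sinh\xi-1)/\xi$ has an integrable kernel, so $(D/\sinh D-1)b$ has a bounded primitive. Up to an error $O(\e^{10})$, the rest of the integrand in \eqref{e:phase} is centered, of size $\sigma^{3/2}$ and of range $O(\varrho)$. Kolmogorov's maximal inequality on alternate blocks bounds its integral in probability by $\sigma^{3/2}\sqrt{L\varrho}=o(1/\e)$.
\end{proof}

\subsection{The system in the energy space}

Set $m=\K_0v$ and $U=(\zeta,m)$. Equip $L^2\times H^{1/2}$ with the scalar product $\int(\zeta\zeta'+m\K_0^{-1}m')$, whose norm we denote by $\|\cdot\|$. System \eqref{e:ww} reads
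\begin{equation}\label{e:abs}
\partial_tU=\A(U+Q(U))+F,
\end{equation}
where
\[
\A U=-(m_x,\K_0\zeta_x),\qquad Q(U)=(\mathcal B,q-m),
\]
and $F$ is the source of \eqref{e:ww} with $\K_0$ applied to its second component. The operator $\A$ is skew-adjoint. By \eqref{e:shape}, $U+Q(U)$ is the gradient of the Hamiltonian $\frac12\int(\zeta^2+vq)$, so that $dQ(U)$ is symmetric.

Let $P$ be the spectral projector of $i\A$ on $[-1,1]$. As a regular substitute for the singular operator $\A^{-1}$ we use
\begin{equation}\label{e:J}
\mathcal J=\A^{-1}(1-P).
\end{equation}
By Lemma~\ref{lem:K}, the norm of $(1-\A^2)^nU$ is equivalent to that of $U$ in $H^n\times H^{n+1/2}$. Hence $P$ and $\mathcal J$ are bounded on these spaces. We also have $\|\A U\|\lesssim\|U_x\|_{L^2}$, and
\begin{equation}\label{e:P}
\|PU\|_{H^s}\lesssim\|U\|_{L^2},\qquad \|\partial_xPU\|_{H^s}\lesssim\|\A PU\| .
\end{equation}

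By Lemma~\ref{lem:K}, for each $s$ there is $s'$ such that $Q:H^{s'}\to H^s$ is smooth near $0$. By \eqref{e:shape}, its Taylor expansion starts with
\begin{equation}\label{e:Q2}
Q^{(2)}(U)=\big(\tfrac12v^2-\tfrac12m_x^2,\ \zeta v+\K_0\partial_x(\zeta m_x)\big),\qquad v=pm-\partial_x\mathcal Tm_x .
\end{equation}
Put $[U]_s=\|U\|_{L^\infty}+\|U_x\|_{H^s}+\e\|U\|_{L^2}$. Let $n\ge1$. If $[U]_{s'}\lesssim\e^2$ and $[h_i]_{s'}\lesssim\e^{2+j_i}$ for $i<n$, then
\begin{equation}\label{e:Q}
\|d^nQ(U)[h_1,\dots,h_n]\|_{H^s}\lesssim\e^{2+j_1+\dots+j_{n-1}}\|h_n\|_{H^{s'}} .
\end{equation}
For $Q^{(2)}$ this is read from \eqref{e:Q2}. The bound for $Q-Q^{(2)}$ contains at least two Sobolev norms among those of $U,h_1,\dots,h_{n-1}$, and each is at most $C\e^{-1}[\,\cdot\,]_{s'}$.

\section{Linear waves over the random bottom}\label{s:lin}

Define the pulses $\Psi_\pm[\Phi,s](x)=\Phi(\e(\theta(x)-s))e_\pm$, and $\mathcal L_\pm=\nu\partial_X^2\mp\frac16\partial_X^3$. Set
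\[
\mathcal E(\Phi,s)=\max_\pm\sup_{0\le t\le T_\e}\big\|e^{t\A}P\Psi_\pm[\Phi,s]-\Psi_\pm[e^{\e^3t\mathcal L_\pm}\Phi,s\pm t]\big\|_{L^\infty}.
\]

\begin{prop}\label{pr:lin}
For $\Phi\in H^1(\R)$ we have $\mathcal E(\Phi,s)\lesssim\|\Phi\|_{H^1}$ and $\sup_{|s|\le T_\e}\E\,\mathcal E(\Phi,s)\to0$.
\end{prop}

The norm is taken over the whole line, so this controls the scattered wave as well as the front. The proof uses transfer matrices and moments at several frequencies, as in \cite{CF,FGPS}.

\subsection{The Green function}

Define $\tilde\theta$ by $\tilde\theta'=(1+\frac12\mu)/c$ and $\tilde\theta(-L)=-L/c$. For $\omega\in\R$ put $\mathsf n=\frac{i\e\omega}{2c}\mu\,e^{2i\e\omega\tilde\theta}$, and consider on $[-L,L]$ the system
\begin{equation}\label{e:ode}
a_+'=\bar{\mathsf n}\,a_-,\qquad a_-'=\mathsf n\,a_+ .
\end{equation}
Its transfer matrix from $-L$ has the form $M=\big(\begin{smallmatrix}\bar\alpha&\beta\\ \bar\beta&\alpha\end{smallmatrix}\big)$ with $|\alpha|^2-|\beta|^2=1$. The quantities $r=\beta/\alpha$, $\tr=1/\alpha$ and $\ell=\bar\beta/\alpha$ are bounded by $1$, and
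\begin{equation}\label{e:ric}
r'=\bar{\mathsf n}-\mathsf nr^2,\qquad \tr'=-\mathsf nr\tr,\qquad \ell'=\mathsf n\tr^2 .
\end{equation}
Let $G_\omega(x,y)$ be the matrix whose columns solve \eqref{e:ode} for $x\ne y$, satisfy $a_+(-L)=a_-(L)=0$, and jump at $y$ by $(1,0)$ and $(0,-1)$ respectively. For $x>y$,
\begin{equation}\label{e:G}
G_\omega(x,y)=M(x)\binom1{-\ell(L)}\big(\alpha(y),\beta(y)\big),
\end{equation}
that is,
\begin{equation}\label{e:Gij}
G_{21}=\frac{\ell(x)-\ell(L)}{\tr(x)\tr(y)},\qquad G_{11}=\frac{\tr(x)}{\tr(y)}+r(x)G_{21},\qquad G_{i2}=r(y)G_{i1}.
\end{equation}
Set $G^0_\omega(x,y)=e^{-\nu\omega^2\e^3|x-y|}\operatorname{diag}(1_{x>y},1_{x<y})$.

\begin{lem}\label{lem:G}
For every real even $\chi\in C_c^\infty(\R)$,
\[
\sup_{|y|\le L}\E\sup_{|x|\le L}\ \sup_{t_1\in\R}\Big|\int\chi(\omega)e^{-i\omega t_1}(G_\omega-G^0_\omega)(x,y)\,d\omega\Big|\to0 .
\]
\end{lem}

\begin{proof}
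The reflected medium satisfies the same assumptions, and a change of origin of $\tilde\theta$ only shifts $t_1$ in each entry. We may thus restrict to $x>y$. Put $\delta=\e^{3/2}$, so that $|\mathsf n|\lesssim\delta$. Let $\F_z$ be generated by $\mu|_{(-\infty,z]}$.

\step1 An expansion.\\
Add $\vartheta=\e(\tilde\theta-z/c)$ to the unknowns of \eqref{e:ode} or \eqref{e:ric}, taken at finitely many frequencies. The resulting state $\mathbf x$ solves $\mathbf x'=\e\mu(z)\mathsf X(z,\mathbf x)$, where the vector field $\mathsf X(z)$ is deterministic and is a trigonometric polynomial in $\e z$. For a smooth function $\phi$,
\begin{multline*}
\frac d{dz}\phi(\mathbf x(z))=\e\mu(z)(\mathsf X(z)\phi)(\mathbf x(z-\varrho))\\
+\e^2\int_0^\varrho\mu(z)\mu(z-u)(\mathsf X(z-u)\mathsf X(z)\phi)(\mathbf x(z-u))\,du .
\end{multline*}
The first term has zero mean given $\F_{z-\varrho}$. In the second, replace $\mathbf x(z-u)$ by $\mathbf x(z-2\varrho)$, and note that $\mu(z)\mu(z-u)$ is independent of $\F_{z-2\varrho}$. This yields
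\begin{equation}\label{e:exp}
\E\Big[\frac d{dz}\phi(\mathbf x(z))\,\Big|\,\F_{z-2\varrho}\Big]=\e^2\int_0^\varrho\mathcal C(u)(\mathsf X(z-u)\mathsf X(z)\phi)(\mathbf x(z-2\varrho))\,du+O(\delta^3\varrho^2\phi_3).
\end{equation}
Here $\phi_3$ bounds three derivatives of $\phi$ along the fields $\mathsf X$ on the last $2\varrho$ units of the trajectory. On an initial interval of length $2\varrho$ we use instead the pathwise bound $|\mathbf x'|\lesssim\delta$, relative to the size of the state.

\step2 Moments and continuity.\\
The choice $\phi=|M|^{2n}$ in \eqref{e:exp} gives $\frac d{dz}\E\phi\lesssim\e^3\E\phi$. Hence all moments of $M(z)$ are bounded, uniformly for $|z|\le L$ and $\omega\in\operatorname{supp}\chi$. The same holds for $M(z)M(z_0)^{-1}$.

For $\phi=|M(z)M(z_0)^{-1}-\mathrm{Id}|^4$ and $d=\E\phi$, H\"older's inequality gives
\[
d'\lesssim\e^3(d^{1/2}+\delta^2\varrho^2)+\delta^3\varrho^2(d^{1/4}+\delta\varrho)\lesssim\e^3(d^{1/2}+\e^3\varrho^4).
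\]
Thus $d^{1/2}\lesssim\e^3(z-z_0+\varrho^4)$, and $\E|M(z)-M(z_0)|^3\lesssim(|z-z_0|/L)^{3/2}$ whenever $|z-z_0|\ge\varrho^4$. Apply Kolmogorov's chaining argument on a grid of mesh $\varrho^4$, and the pathwise bound inside each cell. We obtain
\[
\E\sup_{|z-z'|\le\eta L}|M(z)-M(z')|^3\lesssim\eta^{1/4}+o(1).
\]
By \eqref{e:G} and $|\ell|\le1$, it now suffices to prove the lemma without the supremum over $x$, uniformly in $x>y$.

\step3 Averaging.\\
Fix $\omega_1,\dots,\omega_4$ with distinct nonzero moduli, and put $\omega_{-j}=-\omega_j$. For the system \eqref{e:ric} at these four frequencies,
\[
\mathsf X(z)=\frac1{2c}\partial_\vartheta+\sum_{j=\pm1,\dots,\pm4}\frac{i\omega_j}{2c}e^{2i\omega_j(\e z/c+\vartheta)}X_j ,
\]
where, for $j>0$, $X_j=-r_j^2\partial_{r_j}-r_j\tr_j\partial_{\tr_j}+\tr_j^2\partial_{\ell_j}$ and $X_{-j}=\partial_{r_j}$. Let $\phi$ be a polynomial in the bounded variables $(r_j,\tr_j,\ell_j)$. By Lemma~\ref{lem:stat}, the right-hand side of \eqref{e:exp} equals $\frac12\e^3\kappa\Gamma(\mathsf X(z)^2\phi)(\mathbf x(z))+o(\e^3)$.

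Consider a term of $\mathsf X(z)^2\phi$ carrying a factor $e^{ik\e z}$ with $k\ne0$. Integrating by parts, its integral over any subinterval of $[-L,L]$ is $O(\e^{-1}(1+\delta L))=o(L)$. The remaining terms form the operator
\[
\e^3\sum_{j=1}^4\nu\omega_j^2(X_jX_{-j}+X_{-j}X_j).
\]
The $j$-th bracket acts only on the $j$-th variables, and sends $r_j,\tr_j,\ell_j$ to $-2r_j,-\tr_j,0$. Let $\Xi=\prod_j\Xi_j$, where each $\Xi_j(z)$ is one of
\[
1,\qquad e^{2\nu\omega_j^2\e^3z}r_j(z),\qquad e^{\nu\omega_j^2\e^3z}\tr_j(z),\qquad \ell_j(z).
\]
We conclude that
\begin{equation}\label{e:mart}
\E[\Xi(z_2)\,|\,\F_{z_1}]=\Xi(z_1)+o(1),
\end{equation}
with a deterministic error that is uniform in $-L\le z_1\le z_2\le L$.

\step4 Conclusion.\\
Let $g(\omega)$ be an entry of $(G_\omega-G^0_\omega)(x,y)$. We compute $\E\prod_jg(\omega_j)$ from \eqref{e:Gij}, by expanding the product and applying \eqref{e:mart} three times. The coefficients have bounded moments by Step~2.
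\begin{itemize}
\item Conditioning on $\F_x$ replaces every $\ell_j(L)$ by $\ell_j(x)$.
\item Conditioning on $\F_y$ then replaces every $\tr_j(x)/\tr_j(y)$ by $e^{-\nu\omega_j^2\e^3(x-y)}$.
\item Taking the expectation replaces every $r_j(y)$ by a multiple of $r_j(-L)=0$.
\end{itemize}
These substitutions turn $G$ into $G^0$. Hence $\E\prod_jg(\omega_j)\to0$, uniformly in $x>y$.

Since $g(-\omega)=\overline{g(\omega)}$, the inequalities of Bernstein and Plancherel give
\[
\E\sup_{t_1}\Big|\int\chi ge^{-i\omega t_1}d\omega\Big|^4\lesssim\E\int\Big|\int\chi ge^{-i\omega t_1}d\omega\Big|^4dt_1
=C\int_{\sum\omega_j=0}\prod_j\chi(\omega_j)\,\E\prod_jg(\omega_j).
\]
Almost every point of this hyperplane has distinct nonzero moduli. The lemma follows by dominated convergence.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:lin}}

The deterministic bound follows from \eqref{e:GN} and \eqref{e:P}. By density we may take $\Phi\in C_c^\infty$. We treat $\Psi=\Psi_+[\Phi,s]$; the other sign is symmetric.

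\step1 Reduction to a local operator.\\
Let $\A_0(\zeta,m)=-(m_x,p^{-1}\zeta_x)$. It is skew-adjoint on $L^2\times L^2(p\,dx)$, and $\|\A_0U\|_{L^2}\sim\|U_x\|_{L^2}$. Let $\chi$ be an even cut-off equal to $1$ on $[-K,K]$, and set
\[
f(t)=\exp\big(t(\A_0+\tfrac16\A_0^3)\big)\chi(i\A_0/\e)\Psi .
\]
Put $m=f_2$ and $\zeta=(f+\frac16\A_0^2f)_1+\mathcal T\partial_x\partial_tm$. Lemma~\ref{lem:p} gives $\K_0^{-1}m_t+\zeta_x=0$ exactly. It also gives, in $L^2$,
\[
\zeta_t+m_x=(\tfrac13-\mathcal T)(\A_0^3f)_1+O_K(\e^{9/2})=O_K\big((\sigma+\e)\e^{5/2}\big).
\]
Therefore $\|e^{t\A}f(0)-f(t)\|\le C_K$ for $t\le T_\e$. In addition, $\|\Psi-f(0)\|\lesssim K^{-1}\e^{-1/2}+\e^{1/2}$ and $\|(1-P)\Psi\|\lesssim\e^{1/2}$. Both $e^{t\A}P\Psi$ and $f(t)$ have $x$-derivatives of size $\e^{1/2}$ in $L^2$, uniformly in $K$. By \eqref{e:GN}, their difference is $O(K^{-1/2})+o(1)$ in $L^\infty$.

It thus suffices to show, for fixed $\chi$ and with $\tau=\e^3t$, that
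\begin{equation}\label{e:goal}
\E\sup_{0\le t\le T_\e}\|f(t)-\Psi_+[\chi(D)e^{\tau\mathcal L_+}\Phi,s+t]\|_{L^\infty}\to0 .
\end{equation}

\step2 Reduction to the Green function.\\
We have $f(t)=\int\e k_\tau(\e t')e^{(t-t')\A_0}\Psi\,dt'$, where $\int k_\tau(t_1)e^{i\omega t_1}dt_1=\chi(\omega)e^{i\tau\omega^3/6}$. The kernels $k_\tau$ are bounded in the Schwartz class, and $e^{t\A_0}\Psi$ is bounded in $L^\infty$.

The translate $\Psi_+[\Phi,s+t]$ solves $U_t=\A_0U$ up to $O(\sigma\e^{1/2})$ in $L^2$. With \eqref{e:GN}, this proves \eqref{e:goal} on the range $t\le\e^{-5/4}$.

For larger $t$, only the times $t-t'\in[0,2T_\e]$ matter. During these times the wave stays in $[-L/2,L/2]$, by finite speed of propagation. By Lemma~\ref{lem:stat} and Duhamel's formula, we may therefore replace $p$ by $c^{-2}(1+\mu1_{[-L,L]})$. We may also replace the flow by its product with $1_{t>t'}$, and ignore the region $|x|>L$.

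Now take the Fourier transform in time, at frequency $\e\omega$, and write the unknown as
\[
a_+e^{i\e\omega\tilde\theta}(1,c)+a_-e^{-i\e\omega\tilde\theta}(1,-c).
\]
The homogeneous equation becomes \eqref{e:ode}. The outgoing resolvent kernel extends continuously to real frequencies, since $\alpha(L)\neq0$. It is given by $G_\omega$, up to the phases above and to constant-in-$\omega$ matrices $\mathrm{Id}+O(\sigma)$.

\step3 Conclusion.\\
Since $\theta(cs)-s$ has variance $O(\e^{-2})$, the pulse $\Psi$ is supported in $\{|y-cs|\le R/\e\}$ with probability close to one when $R$ is large. We integrate Lemma~\ref{lem:G} against $\e\,dy$ over this deterministic interval. The phases only shift $t_1$, and the factor $e^{i\tau\omega^3/6}$ is a convolution in $t_1$ with a bounded $L^1$ kernel. We may thus replace $G$ by $G^0$, and $f(t,x)$ becomes
\[
\frac\e{2\pi}\int_{y<x}\Phi(\e(\theta(y)-s))\int\chi(\omega)\,e^{i\tau\omega^3/6-\nu\omega^2\e^3(x-y)+i\e\omega(\tilde\theta(x)-\tilde\theta(y)-t)}\,d\omega\,dy\ e_+ .
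\]
The inner integral decays rapidly in $\e(\tilde\theta(x)-\tilde\theta(y)-t)$. Only those $y$ with $|\tilde\theta(x)-\tilde\theta(y)-t|\le\e^{-9/8}$ contribute, and for them $y<x$ and $\e^3(x-y)=\tau+o(1)$. By \eqref{e:phase} we may replace $\tilde\theta$ by $\theta$. Since $\theta'=1+O(\sigma)$, the change of variable $X=\e(\theta(y)-s)$ gives \eqref{e:goal}.\qed

\section{Construction of approximate solutions}\label{s:app}

All functions in this section are defined for $t\le T_\e$ and vanish for $t\le-1/\e$. We write $h=\OO(\lambda)$ if $\sup_t\|\partial_t^kh\|_{H^s}\le C_{k,s}\lambda\e^k$ for all $k,s$. We call $U$ \emph{admissible} if $U=\OO(\e^{3/2})$ and $\sup_t[\partial_t^kU]_s\le C_{k,s}\e^{2+k}$ for all $k,s$. For admissible $U$ and $h=\OO(\lambda)$, estimate \eqref{e:Q} gives $Q(U)=\OO(\e^{7/2})$ and $dQ(U)h=\OO(\e^2\lambda)$.

\begin{prop}\label{pr:app}
There are random variables $\Delta_\e$, tending to $0$ in probability, and a constant $\Delta_*>0$ with the following property. If $\Delta_\e\le\Delta_*$, then for every $N$ and $\e\le\e_N$ there is an admissible $U^N=(\zeta^N,\K_0v^N)$ that solves \eqref{e:abs} up to $\OO(\e^N)$, and
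\[
\sup_{0\le t\le T_\e}\|(\zeta^N,v^N)-\kdv\|_{L^\infty}\lesssim\e^2\Delta_\e^{1/4}.
\]
\end{prop}

Spatial derivatives do not commute with $\A$, so we estimate time derivatives, as in \cite{BK,MG}. The basic tool is the following.

\begin{lem}\label{lem:en}
Let $S(t)$ be symmetric on $\operatorname{Ran}P$, with $\|S\|\lesssim\e^2$ and $\|S_t\|\lesssim\e^3$. Let $h,g,r$ take values in $\operatorname{Ran}P$ and satisfy $h_t=\A(h+Sh+g)+r$. Then
\[
\|h(t)\|\lesssim\int_{-\infty}^t(\|g_t\|+\|r\|).
\]
\end{lem}

\begin{proof}
Let $y=h+Sh+g$, so that $y_t=(1+S)(\A y+r)+S_th+g_t$. Since $\A$ is skew-adjoint,
\[
\frac d{dt}\langle(1+S)^{-1}y,y\rangle\lesssim\|y\|\big(\e^3\|y\|+\e^3\|g\|+\|g_t\|+\|r\|\big).
\]
We conclude by Gronwall's lemma and $\|g\|\le\int\|g_t\|$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:app}}

\step1 A linear approximation.\\
Let $\rho$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $n_\pm=\mp\partial_X(u_\pm^2)$ and
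\[
\tilde F=\e^3\sum_\pm f_\pm(\e t,\e\theta)e_\pm,\qquad
\mathcal N=\e^5\rho(\e t)\sum_\pm n_\pm\big(\e^3t,\e(\theta\mp t)\big)\big(\tfrac34e_\pm-\tfrac14e_\mp\big).
\]
Define $Y$ by $Y_t=\A Y+P(\tilde F+\mathcal N)$. Differentiating in time gives $Y=\OO(\e^{3/2})$. The equation then gives $\A Y=\OO(\e^{5/2})$. By \eqref{e:P} and \eqref{e:GN}, $Y_x=\OO(\e^{5/2})$ and $Y$ is admissible.

In Duhamel's formula for $Y$, apply Proposition~\ref{pr:lin}, with $2T$ in place of $T$, to the source at each time. By dominated convergence, the resulting errors have expectation $o(\e^2)$. Up to a further error $o(\e^2)$, the terms coming from $\tilde F$ and from $\frac34e_\pm$ reproduce the Duhamel formula for \eqref{e:kdvb},
\[
u_\pm(\tau)=e^{\tau\mathcal L_\pm}u_\pm(0)+\tfrac34\int_0^\tau e^{(\tau-\tau')\mathcal L_\pm}n_\pm(\tau')\,d\tau' .
\]
The terms coming from $\frac14e_\mp$ are bounded by
\[
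\e^2\int_0^\tau\big|e^{(\tau-\tau')\mathcal L_\mp}n_\pm(\tau')\big|\big(\e(\theta\pm t)\mp2\e^{-2}\tau'\big)\,d\tau' .
\]
This is $o(\e^2)$ uniformly, because the profiles lie in a compact subset of $C_0(\R)$. Hence
\[
\Delta':=\e^{-2}\sup_{0\le t\le T_\e}\|Y-\kdv\|_{L^\infty}\to0\quad\text{in probability}.
\]

Next, set $Q_0(\zeta,m)=(\frac12m^2,\zeta m)$. By \eqref{e:Q2} and Lemma~\ref{lem:p}, $Q(Y)=Q_0(Y)+\OO(\e^4)$. Interpolation in time gives $\|\partial_t(Y-\kdv)\|_{L^\infty}\lesssim\e^3\sqrt{\Delta'}$. Since $Q_0$ is quadratic, for $t\geq0$,
\[
\|\partial_tQ_0(Y)-\partial_tQ_0(\kdv)\|_{L^2}\lesssim\e^{9/2}\sqrt{\Delta'} .
\]
Moreover $Q_0(e_\pm)=\frac34e_\pm-\frac14e_\mp$. So $\partial_tQ_0(\kdv)-\mathcal N$ is $O(\e^{9/2})$ in $L^2$, and it is $o(\e^{9/2})$ once $\e t\to\infty$, since the two pulses separate. Finally, $\|F-\tilde F\|_{L^2}\lesssim\e^3$ on a time interval of length $1/\e$, and it vanishes elsewhere. Altogether,
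\[
\Delta_\e:=\e^{1/2}+\Delta'+\e^{-3/2}\int_{-\infty}^{T_\e}\|P(F-\tilde F+\partial_tQ(Y)-\mathcal N)\|\,dt\to0\quad\text{in probability}.
\]
The rest of the proof is deterministic.

\step2 The truncated system.\\
Let $W$ solve the ordinary differential equation $W_t=\A(W+PQ(W))+PF$ in $\operatorname{Ran}P$, and write $W_k=\partial_t^kW$. Choose $C_0$ such that $[\partial_t^jY]_0\le\frac12C_0\e^{2+j}$ for $j\le2$. We work on the maximal interval where
\begin{equation}\label{e:boot}
[W_j]_0\le C_0\e^{2+j},\qquad j=0,1,2 .
\end{equation}
By \eqref{e:P}, all the norms $[\cdot]_s$ are equivalent on $\operatorname{Ran}P$. We claim that on this interval
\begin{equation}\label{e:Wk}
\|W_k\|\lesssim\e^{3/2+k}\quad\text{for all }k,
\end{equation}
with constants depending on $C_0$. Observe first that \eqref{e:Wk} for all $k\le j+1$ implies
\begin{equation}\label{e:Wj}
\|\A W_j\|\lesssim\e^{5/2+j},\qquad [W_j]_0\lesssim\e^{2+j}.
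\end{equation}
This follows by induction on $j$ from the equation, \eqref{e:Q}, \eqref{e:P} and \eqref{e:GN}.

For $k=0$, apply Lemma~\ref{lem:en} with $S=P\int_0^1dQ(\lambda W)\,d\lambda$. For $k\ge1$, apply it to $h=W_k$, with
\[
S=PdQ(W),\qquad g=P(\partial_t^kQ(W)-dQ(W)W_k),\qquad r=P\partial_t^kF .
\]
The derivative $g_t$ is a sum of terms $Pd^nQ(W)[W_{j_1},\dots,W_{j_n}]$ with $n\ge2$, $1\le j_1\le\dots\le j_n\le k$ and $\sum j_i=k+1$. For $i<n$ we have $j_i\le\max(2,k-2)$, so $[W_{j_i}]_0$ is controlled by \eqref{e:boot} or by \eqref{e:Wj} and the induction hypothesis. Then \eqref{e:Q} gives $\|g_t\|\lesssim\e^3\|W_k\|+\e^{k+9/2}$. Gronwall's lemma proves \eqref{e:Wk}.

Now let $h=W-Y+PQ(Y)$ and $S=P\int_0^1dQ(Y+\lambda(W-Y))\,d\lambda$. Then
\[
h_t=\A\big(h+Sh-SPQ(Y)\big)+P(F-\tilde F+\partial_tQ(Y)-\mathcal N).
\]
Lemma~\ref{lem:en} yields $\|W-Y\|\lesssim\e^{3/2}\Delta_\e$. Interpolating in time with \eqref{e:Wk} for $k=4$, and then using \eqref{e:Wj} and \eqref{e:GN}, we get
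\[
[\partial_t^j(W-Y)]_0\lesssim\e^{2+j}\Delta_\e^{1/4},\qquad j\le2 .
\]
If $\Delta_*$ is small, this improves \eqref{e:boot}. Hence $W$ exists up to $T_\e$, is admissible, and satisfies $\|W-\kdv\|_{L^\infty}\lesssim\e^2\Delta_\e^{1/4}$ for $t\geq 0$. By Lemma~\ref{lem:p}, applying $\K_0^{-1}$ to the second component of $W$ changes it by $O(\e^{5/2})$ in $L^\infty$.

\step3 Correctors of all orders.\\
Suppose that $U$ is admissible and that, for some $\lambda\le\e^3$,
\begin{equation}\label{e:ind}
U_t=\A(U+Q(U)+E)+F,\qquad (1-P)E=\OO(\lambda),\qquad PE=\OO(\e^2\lambda).
\end{equation}
This holds for $U=W$ and $\lambda=\e^3$, with $E=-(1-P)Q(W)-\mathcal JF$. Indeed, $F$ differs by $\OO(\e^3)$ from the source $F_0$ of \eqref{e:ww}, and $\mathcal JF_0=\mathcal J^2\A F_0=\OO(\e^{7/2})$.

Define $h=(1-P)E+h'$, where $h'\in\operatorname{Ran}P$ solves the linear equation
\[
h'_t=\A\big(h'+PdQ(U)h-PE\big).
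\]
Apply Lemma~\ref{lem:en} to $\partial_t^kh'$, with $S=PdQ(U)$. By induction on $k$, the corresponding $g$ satisfies $\|g_t\|\lesssim\e^3\|\partial_t^kh'\|+\e^{3+k}\lambda$. Hence $h=\OO(\lambda)$, and $U+h$ is admissible. It satisfies the equation in \eqref{e:ind} with $E$ replaced by
\[
E^+=\mathcal JE_t-(1-P)dQ(U)h-\big(Q(U+h)-Q(U)-dQ(U)h\big).
\]
We have $(1-P)E^+=\OO(\e\lambda)$ and $PE^+=\OO(\lambda^2)=\OO(\e^3\lambda)$. So \eqref{e:ind} holds with $\e\lambda$ in place of $\lambda$. After finitely many iterations we obtain $U^N=W+\OO(\e^3)$.\qed

\section{Proof of the convergence result}\label{s:proof}

\subsection{Structure of the proof}

We work on the event $\{\Delta_\e\le\Delta_*\}$ and look for a solution $(\zeta,v)=(\zeta^N,v^N)+w$, with $w=0$ for $t\le-1/\e$. Write \eqref{e:ww} as $\mathfrak F(w)=0$, and set
\[
|w|_s=\sum_{j\le2}\sup_{t\le T_\e}\|\partial_t^jw\|_{H^s},\qquad |r|'_s=\sum_{j\le1}\sup_{t\le T_\e}\|\partial_t^jr\|_{H^s}.
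\]

\begin{prop}\label{pr:inv}
There are exponents $d$ and $C_s$, independent of $N$, with the following property. If $w$ is smooth and $|w|_d\le\e^3$, and if $r$ is smooth and vanishes for $t\le-1/\e$, then $\mathfrak F'(w)h=r$ has a smooth solution $h$ that vanishes for $t\le-1/\e$. For $\e\le\e_{N,s}$,
\[
|h|_s\le\e^{-C_s}\big(|r|'_{s+d}+|w|_{s+d}|r|'_d\big).
\]
\end{prop}

The point is that the loss is polynomial in $\e$, so that it is compensated by the accuracy of $U^N$. As in \cite{La,AL}, we then conclude by a Nash--Moser iteration.

\subsection{Proof of Proposition~\ref{pr:inv}}

\step1 The linearized system.\\
Write $h=(\eta,\dot v)$, and introduce Alinhac's good unknown $u=\dot v-\partial_x(B\eta)$. Put $a=1+B_t+VB_x$ and $\K=\K(\zeta)$. By \eqref{e:shape}, the variation of $q$ is $\dot q=V\eta+\K u$. That of $\mathcal B$ is $V\dot v+B\dot q_x-BV\eta_x$. Hence $Z=(\eta,u)$ solves
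\begin{equation}\label{e:linz}
Z_t=(\sA+\X)Z+\tilde r,\qquad \sA Z=-\partial_x(\K u,a\eta),\qquad \X Z=-\partial_x(VZ),
\end{equation}
with $\tilde r=(r_1,r_2-\partial_x(Br_1))$. For any given $k$, if $d$ is large, the following bounds hold in $W^{k,\infty}$:
\begin{equation}\label{e:H}
\zeta,\ V,\ a-1=O(\e^2),\qquad \zeta_t,\ V_t,\ a_t,\ \partial_x(V/p)=O(\e^3).
\end{equation}
Indeed, take first $w=0$. The first equation of \eqref{e:ww} shows that $q_x$ is $\OO(\e^{5/2})$, and is $O(\e^3)$ in $W^{k,\infty}$. Thus $B=\OO(\e^{5/2})$ and $a-1=\OO(\e^{7/2})$. Since $q-m=\OO(\e^{7/2})$, also $m_x=O(\e^3)$ in $W^{k,\infty}$, and $V=pm+O(\e^3)$ by Lemma~\ref{lem:p}. Adding $w$ changes all the quantities in \eqref{e:H} by $O(\e^3)$.

For fixed $\e$, system \eqref{e:linz} is symmetrized by the scalar product
\[
\langle Z,Z'\rangle_t=\int(a\eta\eta'+u\K u'),
\]
and it has smooth solutions by the usual mollification argument. It remains to estimate them.

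\step2 An operator calculus.\\
Let $\mathcal H^s=H^{s/2}\times H^{(s-1)/2}$. An operator has \emph{order} $n$ if it maps $\mathcal H^s$ to $\mathcal H^{s-n}$ uniformly in $t$ and $\e$. Only a bounded range of $s$ is needed, which fixes $k$ in \eqref{e:H}. Adjoints refer to $\langle\cdot,\cdot\rangle_t$.

The operator $\sA$ is skew-adjoint. By Lemma~\ref{lem:K}, $-\sA^2$ equals $a|D|$ up to an operator bounded on Sobolev spaces. Set $\Lambda=(1-\sA^2)^{1/2}$. By elliptic regularity, interpolation and duality, $\|\Lambda^sZ\|_t\sim\|Z\|_{\mathcal H^s}$.

The operator $\V Z=(Vu/a,\K^{-1}(V\eta))$ is symmetric, and $\X=\sA\V$. Moreover,
\[
\mathcal Y:=[\sA,\V]=\X+\X^*=\operatorname{diag}\Big(\frac Va\partial_xa-\partial_xV,\ \K^{-1}V\partial_x\K-\partial_xV\Big),
\]
where functions act by multiplication and products are compositions. Let $\mathfrak C^n$ be the class of operators $C$ such that $C$, $\e^{-1}\partial_tC$ and $\e^{-2}[\X,C]$ have order $n$. By Lemma~\ref{lem:K}, $\K^{\pm1}$ are classical multipliers up to smoothing operators. So \eqref{e:H} and the standard commutator estimates give
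\[
\sA\in\mathfrak C^1,\qquad \e^{-2}\V\in\mathfrak C^1,\qquad \e^{-2}\mathcal Y\in\mathfrak C^0,\qquad \e^{-3}\partial_t\sA\text{ has order }1 .
\]

Define $\Ly(C)=\int_0^\infty e^{-\lambda\Lambda}Ce^{-\lambda\Lambda}d\lambda$. It is the unique finite-order solution $C'$ of $\Lambda C'+C'\Lambda=C$. Since $\int_0^\infty\|\Lambda^{1/2}e^{-\lambda\Lambda}Z\|_t^2d\lambda=\frac12\|Z\|_t^2$, and since $\Ly$ commutes with left and right multiplication by powers of $\Lambda$, it lowers the order by one. If $\mathsf D$ denotes $\partial_t$ or a commutator with a fixed operator, then
\[
\mathsf D\Lambda=-\Ly(\mathsf D(\sA^2)),\qquad \mathsf D\Ly(C)=\Ly\big(\mathsf DC-(\mathsf D\Lambda)\Ly(C)-\Ly(C)\,\mathsf D\Lambda\big).
\]
Consequently $\Lambda^{\pm1}\in\mathfrak C^{\pm1}$, $\Ly$ maps $\mathfrak C^n$ to $\mathfrak C^{n-1}$, and $\e^{-3}\partial_t\Lambda^{-1}$ has order $-1$. Also $[\Lambda,\V]=-\Ly(\sA\mathcal Y+\mathcal Y\sA)$ belongs to $\e^2\mathfrak C^0$.

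\step3 The action estimate.\\
We use a modified energy, in the spirit of \cite{HIT}. Define the symmetric operators
\[
C=\V+\Lambda^{-1}(\V+\sA\V\sA)\Lambda^{-1},\qquad \mathcal M_1=\Ly(C),\qquad \mathcal M=\Lambda^{-1}+\mathcal M_1 .
\]
The leading terms of $C$ cancel. Indeed, $\Lambda^2=1-\sA^2$ gives
\[
C=\Lambda^{-1}\big([\Lambda,\V]\Lambda+2\V+\mathcal Y\sA\big)\Lambda^{-1}\in\e^2\mathfrak C^{-1}.
\]
Hence $\mathcal M_1\in\e^2\mathfrak C^{-2}$, and $\langle\mathcal MZ,Z\rangle_t\sim\|Z\|^2_{\mathcal H^{-1/2}}$.

Let $C''=[\sA\Lambda^{-1},\V]$. Then $[\sA,C]=\Lambda C''+C''\Lambda$. To check this, represent left and right multiplication by $\sA$ as $i\omega$ and $i\omega'$, and by $\Lambda$ as $\lambda=\sqrt{1+\omega^2}$ and $\lambda'=\sqrt{1+\omega'^2}$. The claim is then the identity
\[
(\omega-\omega')\Big(1+\frac{1-\omega\omega'}{\lambda\lambda'}\Big)=(\lambda+\lambda')\Big(\frac\omega\lambda-\frac{\omega'}{\lambda'}\Big).
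\]
It follows that $[\sA,\mathcal M_1]=C''=\Lambda^{-1}\X+\X^*\Lambda^{-1}$. All the terms of first order in $V$ therefore cancel:
\[
\mathcal M(\sA+\X)+(\sA+\X)^*\mathcal M=[\mathcal M_1,\X]+\mathcal Y\mathcal M_1 .
\]
The right-hand side is $\e^4$ times an operator of order $-2$. The derivative $\partial_t\mathcal M$ is $\e^3$ times an operator of order $-1$. By \eqref{e:H}, the time derivative of the scalar product contributes $O(\e^3)\|Z\|^2_{\mathcal H^{-1/2}}$.

Write $\|Z\|_{(n)}=\|\eta\|_{H^{n-1/4}}+\|u\|_{H^{n-3/4}}$, so that $\|\cdot\|_{(0)}$ is the norm of $\mathcal H^{-1/2}$. Gronwall's lemma gives, for $t\le T_\e$,
\begin{equation}\label{e:act}
\|Z(t)\|_{(0)}\lesssim\int_{-\infty}^t\|\tilde r\|_{(0)} .
\end{equation}

\step4 Higher derivatives.\\
We differentiate along the corrector, using $\mathsf Z=\partial_x(p\,\cdot)$. We have $\|Z\|_{(n)}\sim\|\mathsf Z^nZ\|_{(0)}+\|Z\|_{(0)}$, and
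\[
[\mathsf Z,\X]=-\partial_x\big(p^2\partial_x(V/p)\,\cdot\,\big).
\]
By \eqref{e:H}, the coefficient is $O(\e^3)$. The commutators $[\mathsf Z^n,\partial_xa]$ and $[\mathsf Z^n,\partial_x\mathsf k]$ cost $n$ and $n-1$ derivatives respectively. In both cases this is half a derivative less than what $\|Z\|_{(n)}$ controls. The remainder $\K-\mathsf k$ is smoothing, with the tame bound of Lemma~\ref{lem:K}. Hence
\[
\|[\mathsf Z^n,\sA+\X]Z\|_{(0)}\lesssim\e^3\|Z\|_{(n)}+\sum_{j\in\{\frac12,1,\dots,n\}}(1+|w|_{d+j})\|Z\|_{(n-j)} .
\]
By interpolation and Young's inequality, the sum is at most
\[
C\e^3\|Z\|_{(n)}+C\e^{-6n}(1+|w|_{d+n})\|Z\|_{(0)} .
\]
Apply \eqref{e:act} to $\mathsf Z^nZ$ and use Gronwall's lemma once more. This gives
\[
\sup_t\|Z\|_{(n)}\lesssim\e^{-3}\sup_t\|\tilde r\|_{(n)}+\e^{-6n-6}(1+|w|_{d+n})\sup_t\|\tilde r\|_{(0)} .
\]
We return to $h$ and read its two time derivatives from the equation. By Lemma~\ref{lem:K} and \eqref{e:shape}, these operations are tame and cost a fixed number of derivatives, which we absorb in $d$. The number $N$ affects only the multiplicative constants, and these are below $\e^{-1}$ for $\e\le\e_{N,s}$.\qed

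\subsection{Proof of Theorem~\ref{th}}

Enlarge $d$ if necessary. By Lemma~\ref{lem:K} and \eqref{e:shape}, if $|w|_{2d}$ and $|h|_{2d}$ are at most $2\e^3$, then
\[
|\mathfrak F(w)|'_s\lesssim1+|w|_{s+d},\qquad |\mathfrak F(w+h)-\mathfrak F(w)-\mathfrak F'(w)h|'_d\lesssim|h|_{2d}^2 .
\]
Moreover $|\mathfrak F'(w)h|'_d\lesssim|h|_{2d}$ for all $h$. Fix $l\ge\max(8d+8,s+2)$. Let $K_0=\e^{-C}$, where $C$ is so large that $K_0$ dominates the cube of the constants of Proposition~\ref{pr:inv} up to order $3l$, and $K_0\geq\e^{-4}$. Set $K_{n+1}=K_n^{3/2}$ and $\Pi_n=1_{|D|\le K_n}$. Starting from $w_0=0$, define
\[
h_n=\mathfrak F'(w_n)^{-1}\mathfrak F(w_n),\qquad w_{n+1}=w_n-\Pi_nh_n .
\]
Put $r_n=|\mathfrak F(w_n)|'_d$ and $b_n=1+|w_n|_{3l}$. We prove by induction that
\[
r_n\le K_n^{-l},\qquad b_n\le K_n^{4d+2},\qquad |w_n|_{l-2}\le\sum_{j<n}K_j^{-1}\le\e^3 .
\]
For $n=0$ this holds if $N$ is chosen large enough, which is allowed because $K_0$ does not depend on $N$. Assume it at rank $n$. Proposition~\ref{pr:inv} gives $|h_n|_0\le K_n^{1/2}r_n$ and $|h_n|_{3l-2d}\le K_n^{1/2}b_n$. Hence
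\[
|\Pi_nh_n|_{l-2}\le K_n^{-1},\qquad b_{n+1}\le K_n^{2d+1}b_n\le K_{n+1}^{4d+2},
\]
\[
r_{n+1}\le C|(1-\Pi_n)h_n|_{2d}+C|\Pi_nh_n|_{2d}^2\le K_n^{8d+3-3l}+K_n^{4d+3-2l}\le K_{n+1}^{-l}.
\]
Thus $w_n$ converges to a solution of $\mathfrak F(w)=0$ with $|w|_s\le\e^3$. Together with Proposition~\ref{pr:app}, this proves existence and the convergence statement.

For uniqueness, let $h$ be the difference between another solution and this one. As long as $h$ is small, it solves the linearized equation with a source bounded in $H^1$ by
\[
C\|h\|_{H^{d}}^2\le C\|h\|_{H^{-2}}\|h\|_{H^{2d+2}} .
\]
Since $\|h\|_{H^{-2}}\lesssim\|Z\|_{(0)}$, estimate \eqref{e:act} and Gronwall's lemma give $h=0$ when $s$ is large.\qed

\end{document}
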